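# The twist conjecture for Artin groups: a counterexample, and a proof for reflection-preserving isomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isomorphic Artin groups whose Coxeter groups are not isomorphic. Their defining graphs are therefore not twist equivalent. This disproves the conjectured classification of Artin groups up to isomorphism and answers a question of Charney. The examples are of type FC, and the smallest one we give has ten generators.

In the opposite direction, we prove the conjecture of Brady, McCammond, Mühlherr and Neumann for all Artin groups: if an isomorphism preserves the set of conjugates of the standard generators, then the defining graphs are twist equivalent. This part uses Fioravanti's theorem on Coxeter groups.

Our construction also gives arbitrarily large families of non-isomorphic Coxeter groups, and of non-isomorphic residually finite Artin groups, with the same profinite completion.

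## 1. Introduction

A *defining graph* $\Gamma$ consists of a finite set $S$ and labels $m(s,t)=m(t,s)\in\{2,3,\dots,\infty\}$ for distinct $s,t\in S$. Its edges are the pairs with finite label. The *Artin group* $A_\Gamma$ is generated by $S$, subject to one *braid relation* $sts\cdots=tst\cdots$ for each edge, with $m(s,t)$ letters on each side. Adding the relations $s^2=1$ gives the *Coxeter group* $W_\Gamma$. We write $g\mapsto\bar g$ for the projection $A_\Gamma\to W_\Gamma$.

For $J\subseteq S$, the subgroups $A_J$ and $W_J$ generated by $J$ are the Artin and Coxeter groups of the induced subgraph [vdL, Bo]. The set $J$ is *spherical* if $W_J$ is finite. The graph $\Gamma$ is of *type FC* if all its cliques are spherical.

Suppose that $S=X\sqcup K\sqcup K^\perp\sqcup Y$, where $K$ is irreducible and spherical, $K^\perp$ is the set of generators outside $K$ that commute with $K$, and no edge joins $X$ to $Y$. An *elementary twist* conjugates $Y$ by the longest element of $W_K$ or, in the Artin group, by the Garside element of $A_K$. The result is again a Coxeter, respectively Artin, generating set, and the new defining graph is the same in both cases [BMMN].

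Two graphs are *twist equivalent* if they are related by such moves and isomorphisms of labelled graphs. Twist equivalent graphs have isomorphic Artin groups and isomorphic Coxeter groups.

### Previous results

For Coxeter groups, Mühlherr's Twist Conjecture was proved in special cases by Ratcliffe–Tschantz [RT], Caprace–Przytycki [CaP], Huang–Przytycki [HP] and Przytycki [Pr], among others. Fioravanti recently proved it in general, which solved the isomorphism problem for Coxeter groups.

Two Coxeter generating sets $S,R$ of a group are *angle-compatible* if every spherical subset of $S$ with at most two elements is conjugate to a subset of $R$.

**Theorem 1.1** (Fioravanti [Fi]). *Angle-compatible Coxeter generating sets differ by a finite sequence of elementary twists and a conjugation.*

For Artin groups the isomorphism problem is open. Work on it has been guided by the following two statements; see [JMS].

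**Question** (Charney [Ch, Problem 28]). *If $A_\Gamma\cong A_{\Gamma'}$, are $\Gamma$ and $\Gamma'$ twist equivalent?*

**Weak twist conjecture** ([BMMN, Conjecture 8.2]). *If two Artin generating sets of a group have the same set of conjugates, then their defining graphs are twist equivalent.*

A positive answer to the Question has been conjectured; see for instance [Sa]. It holds within the following classes:

- right-angled Artin groups (Droms [Dr]);
- spherical Artin groups (Paris [Pa]);
- spherical and affine Artin groups (Hughes–Ng–Ragosta–Scherich–Verberne [HNRSV]).

It also holds whenever one of the graphs is of large type (Vaskou [Va], Martin–Vaskou [MV]). Blasco-García and Paris [BGP] point out that they know no isomorphic Artin groups with non-isomorphic Coxeter groups.

Further cases of the weak twist conjecture come from the combination theorem of Jones–Mangioni–Sartori [JMS] and from Paris–Soroko [PS]. Its literal analogue for Coxeter groups is false [RT].

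### New results

We settle both statements. First, the answer to the Question is no.

**Theorem A.** *There are connected defining graphs $\Lambda,\Lambda'$ of type FC, with ten vertices and all edge labels in $\{2,3\}$, such that*
$$A_\Lambda\cong A_{\Lambda'}\qquad\text{and}\qquad W_\Lambda\not\cong W_{\Lambda'}.$$
*In particular, $\Lambda$ and $\Lambda'$ are not twist equivalent.*

*Moreover, for each $k\ge2$ there are at least $(k-1)!/9^k$ connected graphs of type FC, with $7k+1$ vertices and edge labels in $\{2,3\}$, whose Artin groups are all isomorphic and whose Coxeter groups are pairwise non-isomorphic.*

Second, the weak twist conjecture is true.

**Theorem B.** *For arbitrary defining graphs $\Gamma,\Gamma'$, the following are equivalent.*

1. *The graphs $\Gamma$ and $\Gamma'$ are twist equivalent.*
2. *Some isomorphism $A_\Gamma\to A_{\Gamma'}$ sends each standard generator to a conjugate of a standard generator.*
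3. *Some isomorphism $A_\Gamma\to A_{\Gamma'}$ sends each standard generator to a conjugate of a standard generator or of its inverse.*

Twist equivalence classes are finite and computable, so conditions (2) and (3) are decidable.

Our construction also shows that finite quotients do not classify Coxeter groups or Artin groups. Several families of Coxeter groups are known to be determined among Coxeter groups by their profinite completions, and hyperbolic Coxeter groups of type FC are determined up to finitely many possibilities [CHMV, HMV]. Irreducible spherical Artin groups are distinguished from one another by their completions [GHP, HNRSV]. Rigidity can fail when arbitrary finitely generated residually finite groups are allowed as competitors [CHMV]. To our knowledge, no failure within either class was known.

**Theorem C.** *There are two non-isomorphic virtually free Coxeter groups of rank nine with isomorphic profinite completions.*

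*For each $k\geq 2$ there are at least $(k-1)!/9^k$ pairwise non-isomorphic virtually free Coxeter groups of rank $7k$ with the same profinite completion. The same statement holds for residually finite Artin groups of type FC on $7k$ standard generators.*

Theorems A and C use only classical facts. Theorem B depends on Theorem 1.1, which is at present a preprint. Our contribution to Theorem B is Proposition 4.4, which is independent of that preprint. It says that a reflection-preserving isomorphism of Artin groups automatically preserves angles in the Coxeter quotient.

### The idea of the counterexample

Cut a defining graph along a separating set $J$, and glue it back by a permutation $\pi$ of $J$. A new generator $v$ that commutes only with $J$ is the stable letter of an HNN extension. If an element $g$ induces $\pi$ by conjugation, we can replace $v$ by $gv$. Sliding one side of the graph around this new stable letter reglues it by $\pi$. If $\pi$ is still induced by conjugation after the regluing, we can change the stable letter back to one that commutes with $J$.

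In the Coxeter group, the relation $v^2=1$ prevents these substitutions.

Slide moves are standard in the theory of graphs of groups [Fo]. Stable letters centralising a finite subgroup are central to André's work on the first-order theory of virtually free groups [An]; see [AP] for non-isomorphic Coxeter groups with the same $\forall\exists$-theory. The effect of regluing an amalgam of finite groups on its profinite completion was studied in [GZ].

## 2. Regluing

Let $\Gamma$ be a defining graph on $S=S_1\cup S_2$, and put $J=S_1\cap S_2$. Assume that no edge joins $S_1\setminus J$ to $S_2\setminus J$. Then
$$A_\Gamma=A_{S_1}*_{A_J}A_{S_2},\qquad W_\Gamma=W_{S_1}*_{W_J}W_{S_2}.$$

Let $\pi$ be a label-preserving permutation of $J$. The *regluing* $\Gamma^\pi$ is the graph on $S$ with
$$m^\pi(s,\pi(j))=m(s,j)\qquad(s\in S_2\setminus J,\ j\in J),$$
and with all other labels unchanged.

An element $g$ *realises* $\pi$ if $gjg^{-1}=\pi(j)$ for all $j\in J$. The regluing is *admissible* if $\pi$ is realised both by an element of $A_\Gamma$ and by an element of $A_{\Gamma^\pi}$.

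Let $\Gamma_+$ be obtained from $\Gamma$ by adding a vertex $v$, with $m(v,j)=2$ for $j\in J$ and $m(v,s)=\infty$ for $s\in S\setminus J$. Define $\Gamma^\pi_+$ from $\Gamma^\pi$ in the same way.

**Proposition 2.1.** *If the regluing is admissible, then $A_{\Gamma_+}\cong A_{\Gamma^\pi_+}$.*

*Proof.* Let $g\in A_\Gamma$ realise $\pi$, and replace the generator $v$ by $u=gv$. The relation $vjv^{-1}=j$ becomes $uju^{-1}=\pi(j)$. Do the same for $\Gamma^\pi$, using an element of $A_{\Gamma^\pi}$ that realises $\pi$. We obtain
$$A_{\Gamma_+}\cong E:=\langle A_\Gamma,\,u\mid uju^{-1}=\pi(j),\ j\in J\rangle,$$
$$A_{\Gamma^\pi_+}\cong E':=\langle A_{\Gamma^\pi},\,u\mid uju^{-1}=\pi(j),\ j\in J\rangle.$$

Define $\Phi\colon E'\to E$ and $\Psi\colon E\to E'$ to be the identity on $S_1\cup\{u\}$, and put
$$\Phi(s)=usu^{-1},\qquad \Psi(s)=u^{-1}su\qquad(s\in S_2\setminus J).$$
Both maps respect the relations among elements of $S_1\cup\{u\}$, and those among elements of $S_2\setminus J$.

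The remaining relations of $E'$ are the braid relations of length $m(s,j)$ between $s\in S_2\setminus J$ and $\pi(j)$. The map $\Phi$ sends this pair to $(usu^{-1},uju^{-1})$, which satisfies that relation in $E$.

The remaining relations of $E$ are the braid relations of length $m(s,j)$ between $s\in S_2\setminus J$ and $j$. The map $\Psi$ sends this pair to $(u^{-1}su,u^{-1}\pi(j)u)$, which satisfies that relation in $E'$.

Thus $\Phi$ and $\Psi$ are homomorphisms, and they are mutually inverse. ∎

Without the vertex $v$, the groups still have the same finite quotients.

**Proposition 2.2.** *If the regluing is admissible, then $\widehat{A_\Gamma}\cong\widehat{A_{\Gamma^\pi}}$ and $\widehat{W_\Gamma}\cong\widehat{W_{\Gamma^\pi}}$.*

*Proof.* Let $F$ be a finite group. For a map $\alpha\colon J\to F$, let $n_i(\alpha)$ be the number of homomorphisms from $A_{S_i}\le A_\Gamma$ to $F$ that extend $\alpha$. This number does not change when $\alpha$ is conjugated by an element of $F$.

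The numbers of extensions of $\alpha$ to $A_\Gamma$ and to $A_{\Gamma^\pi}$ are, respectively,
$$n_1(\alpha)\,n_2(\alpha)\qquad\text{and}\qquad n_1(\alpha)\,n_2(\alpha\circ\pi).$$
Suppose that one of them is non-zero. Then $\alpha$ extends to one of the two groups, and the image of an element realising $\pi$ conjugates $\alpha$ to $\alpha\circ\pi$. Hence $n_2(\alpha)=n_2(\alpha\circ\pi)$. So the two products are equal for every $\alpha$.

Summing over $\alpha$, we see that $A_\Gamma$ and $A_{\Gamma^\pi}$ have equally many homomorphisms to every finite group $F$. By induction on $|F|$, they have equally many epimorphisms onto $F$. Finitely generated groups with the same finite quotients have isomorphic profinite completions [DFPR].

The same proof applies to the Coxeter groups, because $\bar g$ realises $\pi$ whenever $g$ does. ∎

The next lemma supplies admissible regluings.

**Lemma 2.3.** *Suppose that the elements of $J$ commute pairwise. Let $i,j\in J$ be distinct. Let $t\in S$ satisfy $m(t,i)=m(t,j)=3$ and commute with $J\setminus\{i,j\}$. Then $h=tijt$ realises the transposition $(i\ j)$.*

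*Proof.* We have
$$hi=tj(iti)=(tjt)it=jtjit=jh.$$
By symmetry, $hj=ih$. Each letter of $h$ commutes with $J\setminus\{i,j\}$. ∎

## 3. The counterexample

We first prove two lemmas for telling amalgams apart. Actions on trees are without inversions, and we use standard Bass–Serre theory [Se]. We write $\Sigma_n$ for the symmetric group and $B_n$ for the braid group on $n$ strands.

### 3.1. Distinguishing amalgams

Consider the following conditions on an amalgam $G=G_1*_CG_2$.

- **(a)** The group $C$ is abelian, and $G_1,G_2$ are not.
- **(b)** Whenever $G_1$ or $G_2$ acts on a tree with abelian edge stabilisers, it fixes a vertex.
- **(c)** If $g\in G_1\cup G_2$ and $C\le gCg^{-1}$, then $C=gCg^{-1}$.

Conditions (b) and (c) hold automatically when $G_1$ and $G_2$ are finite. The following lemma is an instance of rigidity of trees [Fo], and we include a proof.

**Lemma 3.1.** *Let $G_1*_CG_2$ and $G_1'*_{C'}G_2'$ satisfy (a)–(c). After composition with an inner automorphism, any isomorphism between them maps $\{G_1,G_2\}$ to $\{G_1',G_2'\}$ and $C$ onto $C'$.*

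*Proof.* Identify the two groups with a single group $G$, and let $T,T'$ be the Bass–Serre trees. For a vertex $x$ of $T$, the stabiliser $G_x$ fixes a vertex $f(x)$ of $T'$ by (b). This vertex is unique by (a), so $f$ is equivariant. Define $f'$ from $T'$ to $T$ in the same way.

We have $G_x\le G_{f(x)}\le G_{f'f(x)}$, and $x$ is the only vertex of $T$ fixed by $G_x$. Hence $f'f=\mathrm{id}$, and likewise $ff'=\mathrm{id}$. So $f$ is a bijection on vertices and $G_x=G_{f(x)}$.

Extend $f$ by mapping edges to geodesics. We claim that this map is locally injective. Let $y$ and $gy$ be neighbours of $x$, where $g\in G_x$. Suppose that $[f(x),f(y)]$ and $[f(x),f(gy)]$ begin with the same edge $\varepsilon$. Then $g\in G_\varepsilon$.

Write $f(z)$ for the other endpoint of $\varepsilon$. The group $G_\varepsilon=G_x\cap G_z$ fixes the first edge $e$ of $[x,z]$. Therefore
$$G_{[x,y]}\le G_\varepsilon\le G_e.$$
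The edges $[x,y]$ and $e$ lie in the same $G_x$-orbit, so these groups are equal by (c). Hence $gy=y$, which proves the claim.

Thus $f$ embeds $T$ in $T'$. Since it is bijective on vertices, it maps edges to edges. It is therefore an equivariant isomorphism of trees, and the lemma follows. ∎

**Lemma 3.2.** *Let $G=G_1*_CG_2$, where $G_1,G_2$ are finite and non-abelian and $C$ is an elementary abelian $2$-group. Put $G_+=G*_C(C\times\langle v\rangle)$, where $v$ has order two. Let $G'$ and $G'_+$ be of the same form. If $G_+\cong G'_+$, then $G\cong G'$.*

*Proof.* Put $G_3=C\times\langle v\rangle$. The group $G_+$ acts on a tree with a tripod as fundamental domain. The centre and the edges of the tripod have stabiliser $C$, and its leaves have stabilisers $G_1,G_2,G_3$.

Every finite subgroup fixes a vertex, and each $G_i$ fixes only one, since $|G_i|>|C|$. So the maximal finite subgroups of $G_+$ are the conjugates of the $G_i$. The abelian ones are the conjugates of $G_3$.

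Every edge at the vertex fixed by $G_3$ has stabiliser $C$, and $G_3\cap G_1=C$. Hence $C$ is exactly the set of elements of $G_3$ that lie in some other maximal finite subgroup.

It follows that, after a conjugation, an isomorphism $\theta\colon G_+\to G'_+$ satisfies $\theta(G_3)=G_3'$ and $\theta(C)=C'$. Then $\theta(v)=v'c$ for some $c\in C'$. There is an automorphism of $G'_+$ that fixes $G'$ pointwise and exchanges $v'$ with $v'c$. So we may assume that $\theta(v)=v'$. Dividing by the normal closures of $v$ and $v'$ gives $G\cong G'$. ∎

### 3.2. Ten generators

Put
$$J=\{a,b,c,d\},\qquad S_1=J\cup\{p,q,x\},\qquad S_2=J\cup\{r,y\},\qquad \pi=(a\ d).$$
The table defines $\Gamma$ and displays $\Gamma^\pi$. In each row, a dash denotes the label $3$, and all other pairs in that row have label $2$.

| Subset | Coxeter–Dynkin diagram | Coxeter group |
|---|---|---|
| $S_1$, in both graphs | $x-a-p-b\qquad c-q-d$ | $\Sigma_5\times\Sigma_4$ |
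| $S_2$ in $\Gamma$ | $y-a\qquad b-r-c\qquad d$ | $\Sigma_3\times\Sigma_4\times\Sigma_2$ |
| $S_2$ in $\Gamma^\pi$ | $y-d\qquad b-r-c\qquad a$ | $\Sigma_3\times\Sigma_4\times\Sigma_2$ |

All labels between $\{p,q,x\}$ and $\{r,y\}$ are $\infty$.

Let $\Lambda=\Gamma_+$ and $\Lambda'=\Gamma^\pi_+$. These are connected graphs with ten vertices, and they differ only by exchanging the labels $m(y,a)$ and $m(y,d)$. Every clique lies in $S_1$, $S_2$ or $J\cup\{v\}$, so both graphs are of type FC.

**The Artin groups are isomorphic.** By Lemma 2.3, in both $A_\Gamma$ and $A_{\Gamma^\pi}$ the elements
$$pabp,\qquad rbcr,\qquad qcdq$$
realise $(a\ b)$, $(b\ c)$ and $(c\ d)$. These transpositions generate $\mathrm{Sym}(J)$, so the regluing is admissible. Proposition 2.1 gives $A_\Lambda\cong A_{\Lambda'}$. Proposition 2.2 gives $\widehat{W_\Gamma}\cong\widehat{W_{\Gamma^\pi}}$.

**The Coxeter groups are not isomorphic.** Suppose that $W_\Gamma\cong W_{\Gamma^\pi}$. The factors $W_{S_1}$ and $W_{S_2}$ have orders $2880$ and $288$. By Lemma 3.1, some isomorphism therefore maps each factor of $W_\Gamma$ onto the corresponding factor of $W_{\Gamma^\pi}$.

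The centre of $W_{S_2}$ is $\langle d\rangle$ for $\Gamma$ and $\langle a\rangle$ for $\Gamma^\pi$. So this isomorphism sends $d$ to $a$. But in $W_{S_1}=\Sigma_5\times\Sigma_4$, the element $d$ has $6$ conjugates and the element $a$ has $10$. This is a contradiction.

Hence $W_\Gamma\not\cong W_{\Gamma^\pi}$. By Lemma 3.2, $W_\Lambda\not\cong W_{\Lambda'}$.

Amalgams of finite groups are virtually free. We have thus proved the first assertions of Theorems A and C. ∎

## 4. Reflection-preserving isomorphisms

To prove Theorem B we pass to the Coxeter quotient, as Vaskou does in the large-type case [Va]. The difficulty is that Coxeter generating sets with the same reflections need not be angle-compatible. We use a retraction to reduce the question of angles to dihedral Artin groups, where it can be answered directly.

The retraction in the next lemma is essentially that of Charney–Paris [ChP] and Blufstein–Paris [BP]. We give a self-contained construction with the properties we need.

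**Lemma 4.1.** *Let $A=A_\Gamma$ and $J\subseteq S$, and put $\widetilde A_J=\{g\in A:\bar g\in W_J\}$. There is a homomorphism $\rho\colon\widetilde A_J\to A_J$ such that:*

1. *$\rho$ is the identity on $A_J$, and $\overline{\rho(g)}=\bar g$ for all $g\in\widetilde A_J$;*
2. *if $g\in\widetilde A_J$ is conjugate in $A$ to an element of $S$, then $\rho(g)$ is conjugate in $A_J$ to an element of $J$.*

*Proof.* Let $M$ be the set of elements $w\in W=W_\Gamma$ that have minimal length in $W_Jw$. Every element of $W$ is uniquely the product of an element of $W_J$ and an element of $M$. By Deodhar's lemma [GP, Lemma 2.1.2], for $w\in M$ and $s\in S$ exactly one of the following holds: $ws\in M$, or $wsw^{-1}\in J$.

For $(k,w)\in A_J\times M$ and $s\in S$, put
$$(k,w)\cdot s=\begin{cases}(k,ws)&\text{if }ws\in M,\\ (kt,w)&\text{if }wsw^{-1}=t\in J.\end{cases}$$
Each $s$ acts as a bijection that commutes with left multiplication by $A_J$. Under the map $(k,w)\mapsto\bar kw$, it corresponds to right multiplication by $s$ on $W$.

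We check the braid relations. Let $s_1\cdots s_n$ be a reduced word in $W$. Applying its letters in turn to $(1,w)$ gives a pair $(t_1\cdots t_l,w')$, where $t_1,\dots,t_l\in J$ are the letters appended along the way. If $t_j$ is appended at step $i$, then in $W$ we have
$$t_1\cdots t_{j-1}\,t_j\,t_{j-1}\cdots t_1=w\,(s_1\cdots s_{i-1}\,s_i\,s_{i-1}\cdots s_1)\,w^{-1}.$$
A word is reduced exactly when the reflections associated with it in this way are pairwise distinct [Bo, IV.1.4]. So $t_1\cdots t_l$ is a reduced word.

The value of this word in $W_J$, and the element $w'$, are determined by the product $ws_1\cdots s_n\in W$. Two reduced words for the same element of $W_J$ represent the same element of $A_J$ [Bo, IV.1.5]. Hence the pair $(t_1\cdots t_l,w')$ depends only on $w$ and on the value of $s_1\cdots s_n$ in $W$. The two sides of a braid relation are reduced words with the same value. We have therefore defined a right action of $A$.

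For $g\in\widetilde A_J$, the second coordinate of $(1,1)\cdot g$ is $1$. Define $\rho$ by
$$(1,1)\cdot g=(\rho(g),1).$$
The action commutes with left multiplication, so $\rho$ is a homomorphism. Property (1) is immediate.

For (2), let $g=hsh^{-1}\in\widetilde A_J$ with $s\in S$, and write $(1,1)\cdot h=(k,w)$. Since $\bar h=\bar kw$ and $\bar g\in W_J$, we have $wsw^{-1}\in W_J$. Thus $ws$ lies in the coset $W_Jw$ and differs from $w$, so $ws\notin M$. Hence $t=wsw^{-1}$ lies in $J$, and
$$(1,1)\cdot hs=(kt,w)=(ktk^{-1},1)\cdot h.$$
Therefore $\rho(g)=ktk^{-1}$. ∎

**Lemma 4.2.** *Let $D$ be the Artin group on $J=\{s,t\}$, where $m=m(s,t)<\infty$. Let $x,y\in D$ each be conjugate to one of $s^{\pm1},t^{\pm1}$. Suppose that $x,y$ satisfy the braid relation of length $m$, and that $\bar x,\bar y$ generate $W_J$. Then $\{\bar x,\bar y\}$ is conjugate to $\{s,t\}$ in $W_J$.*

*Proof.* View $W_J$ as a reflection group of the plane. Then $\bar x\bar y$ is a rotation of order $m$. It suffices to show that its angle is $\pm2\pi/m$. Indeed, the mirrors of $\bar x$ and $\bar y$ then bound a chamber, and $W_J$ is transitive on chambers. For $m\le4$ there is no other rotation of order $m$, so assume that $m\ge5$.

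Put $\delta=st$, and let $\Delta=sts\cdots$ have $m$ letters. We use the following standard presentations and central subgroups $Z$.

- If $m$ is odd, then $D=\langle\Delta,\delta\mid\Delta^2=\delta^m\rangle$. With $Z=\langle\delta^m\rangle$, we have $D/Z\cong\mathbb Z/2*\mathbb Z/m$.
- If $m$ is even, then $D=\langle s,\delta\mid[s,\delta^{m/2}]=1\rangle$. With $Z=\langle\delta^{m/2}\rangle$, we have $D/Z\cong\mathbb Z*\mathbb Z/(m/2)$.

Let $H$ be the image of $\langle x,y\rangle$ in $D/Z$. It surjects onto $W_J/\bar Z$, which is dihedral of order $2m$ if $m$ is odd and of order $m\geq 6$ if $m$ is even. So $H$ is not abelian.

The braid relation implies that $(xy)^m$ commutes with $x$ and $y$. In a free product of cyclic groups, the centraliser of a non-trivial element is cyclic. It follows that $(xy)^m\in Z$.

Thus $xy$ has finite order in $D/Z$, and its image is conjugate into a finite free factor. So $xy$ is conjugate in $D$ either to some $\delta^n$ or, if $m$ is odd, to some $\Delta\delta^{mn}$.

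Now apply the homomorphism $D\to\mathbb Z$ that sends $s$ and $t$ to $1$. It sends $xy$ to $-2$, $0$ or $2$. For odd $m$ it sends $\Delta\delta^{mn}$ to an odd number, so the second case does not occur. Hence $xy$ is conjugate to $\delta^n$ with $|n|\le1$. Since $\bar x\bar y\ne1$, we have $n=\pm1$. So $\bar x\bar y$ is a rotation by $\pm2\pi/m$. ∎

The next lemma is well known. A *parabolic subgroup of rank two* is a conjugate of some $W_J$ with $|J|=2$.

**Lemma 4.3.** *Two Coxeter generating sets of a group with the same reflections have the same finite parabolic subgroups of rank two.*

*Proof.* We show that these subgroups are the maximal members of the family of finite subgroups generated by two distinct reflections. This family depends only on the set of reflections. We use standard properties of the reflection representation and the Tits cone [Bo, V.3–4].

Any member $\langle r,r'\rangle$ of the family lies in a finite parabolic subgroup, as every finite subgroup does. In that finite reflection group, the pointwise stabiliser of $\mathrm{Fix}(r)\cap\mathrm{Fix}(r')$ is a parabolic subgroup of rank two containing $r$ and $r'$.

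Now let $P\le Q$ be finite parabolic subgroups of rank two. In the dual of the reflection representation, both have fixed subspaces of codimension two, so these subspaces coincide. Since $P$ is the full stabiliser of a point of the Tits cone, we get $Q=P$. ∎

**Proposition 4.4.** *Let $\Gamma,\Gamma'$ have vertex sets $S,S'$. Let $\varphi\colon A_\Gamma\to A_{\Gamma'}$ be an isomorphism such that each $\varphi(s)$, for $s\in S$, is conjugate to an element of $S'$ or to its inverse. Then $\varphi$ induces an isomorphism $\bar\varphi\colon W_\Gamma\to W_{\Gamma'}$, and $\bar\varphi(S)$ is angle-compatible with $S'$.*

*Proof.* Partition $S'$ into classes, two generators being in the same class if they are joined by a path of edges with odd labels. Generators in the same class are conjugate, and the classes form a basis of the free abelian group $H_1(A_{\Gamma'})$. Since $\varphi(S)$ generates $A_{\Gamma'}$, every class occurs, up to sign, as the image of some $\varphi(s)$. So every element of $S'$ is conjugate to some $\varphi(s)^{\pm1}$.

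Consequently $\varphi$ maps the normal closure of $\{s^2:s\in S\}$ onto that of $\{s'^2:s'\in S'\}$. It induces an isomorphism $\bar\varphi$, and the Coxeter generating sets $\bar\varphi(S)$ and $S'$ have the same reflections. This gives the condition in the definition of angle-compatibility for singletons.

Let $s,t\in S$ be distinct, with $m=m(s,t)<\infty$. By Lemma 4.3, after composing $\varphi$ with an inner automorphism we have
$$\langle\bar\varphi(s),\bar\varphi(t)\rangle=W_J$$
for a two-element subset $J\subseteq S'$. Comparing orders shows that the label of $J$ is $m$.

Now $\varphi(s)$ and $\varphi(t)$ lie in $\widetilde A_J\le A_{\Gamma'}$. Put $x=\rho(\varphi(s))$ and $y=\rho(\varphi(t))$. These elements satisfy the braid relation of length $m$, because $\rho$ is a homomorphism. By Lemma 4.1, each is conjugate in $A_J$ to an element of $J$ or to its inverse, and
$$\bar x=\bar\varphi(s),\qquad \bar y=\bar\varphi(t).$$
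Lemma 4.2 shows that $\{\bar\varphi(s),\bar\varphi(t)\}$ is conjugate to $J$. ∎

**Proof of Theorem B.** Elementary twists replace generators by conjugates, so (1) implies (2). Clearly (2) implies (3).

Assume (3). By Proposition 4.4, the group $W_{\Gamma'}$ has angle-compatible Coxeter generating sets with defining graphs $\Gamma$ and $\Gamma'$. By Theorem 1.1, these sets differ by elementary twists and a conjugation. So $\Gamma$ and $\Gamma'$ are twist equivalent. ∎

## 5. Large families

Fix $k\ge2$. Let $\Theta$ be a connected $3$-regular bipartite multigraph with vertex classes $V_1,V_2$ of size $k$. Let $J$ be its set of $3k$ edges.

For each vertex $z$ of $\Theta$, order the three edges at $z$ as $e_1,e_2,e_3$. Introduce two new generators $z',z''$, and form the chain
$$e_1-z'-e_2-z''-e_3,$$
in which consecutive generators have label $3$. Put
$$S_i=J\cup\{z',z'':z\in V_i\}.$$
Give all other pairs within $S_1$ or within $S_2$ the label $2$, and all remaining pairs the label $\infty$.

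This defines a graph $\Gamma(\Theta)$ with $7k$ vertices. The chains of the vertices in $V_i$ partition $S_i$, so
$$A_{S_i}\cong(B_6)^k,\qquad W_{S_i}\cong(\Sigma_6)^k,\qquad A_J\cong\mathbb Z^{3k},\qquad W_J\cong(\mathbb Z/2)^{3k}.$$
Both $\Gamma(\Theta)$ and $\Gamma(\Theta)_+$ are connected and of type FC.

**Lemma 5.1.** *For any two such multigraphs $\Theta,\Theta'$, the graph $\Gamma(\Theta')$ is isomorphic to an admissible regluing of $\Gamma(\Theta)$, by an isomorphism taking $J'$ to $J$.*

*Proof.* Choose label-preserving bijections $\theta_i\colon S_i'\to S_i$ taking $J'$ to $J$. Let $\pi$ be the restriction of $\theta_1\theta_2^{-1}$ to $J$. Using $\theta_1$ on $S_1'$ and $\theta_2$ on $S_2'\setminus J'$ gives an isomorphism $\Gamma(\Theta')\to\Gamma(\Theta)^\pi$.

By Lemma 2.3, the transpositions $(e_1\ e_2)$ and $(e_2\ e_3)$ at each vertex of $\Theta$ are realised in $A_{\Gamma(\Theta)}$. They generate $\mathrm{Sym}(J)$, since $\Theta$ is connected. The same holds for $\Theta'$. So the regluing is admissible. ∎

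**Lemma 5.2.** *The amalgam $A_{\Gamma(\Theta)}=A_{S_1}*_{A_J}A_{S_2}$ satisfies (a)–(c) and is residually finite.*

*Proof.* Write $G_i=A_{S_i}$ and $C=A_J$. Condition (a) is clear.

For (b), write $G_i=H\times H'$ with $H=B_6$ and $H'=(B_6)^{k-1}$. Let $G_i$ act on a tree with abelian edge stabilisers. If some $h\in H$ were hyperbolic, then $H'$ would act on its axis by translations. The non-abelian group $[H',H']$ would then fix an edge, which is impossible. So all elements of the finitely generated group $H$ are elliptic, and $H$ fixes a vertex [Se, I.6.5]. This vertex is unique because $H$ is not abelian. Hence $H'$ fixes it too.

Braid groups are residually finite. By Lemma 4.1, $C$ is a retract of a finite-index subgroup of $G_i$. Therefore $C$ is closed in the profinite topology of $G_i$. If $g\in G_i$ and $C\le gCg^{-1}$, these two subgroups have the same image in every finite quotient of $G_i$. So they are equal, which proves (c).

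For residual finiteness we use Baumslag's method [Ba]. Write $C^n$ for the subgroup of $n$-th powers in $C$. Let $P_i\le G_i$ be the product of the pure braid groups. Then $C\cap P_i=C^2$, and linking numbers show that the elements $j^2$, for $j\in J$, form part of a basis of the free abelian group $H_1(P_i)$. Hence
$$K_i(n)=\ker\big(P_i\to H_1(P_i;\mathbb Z/n)\big)$$
is a finite-index normal subgroup of $G_i$ with $K_i(n)\cap C=C^{2n}$.

Let $g\neq1$ be an element of the amalgam. Choose finite-index normal subgroups $M_i\lhd G_i$ as follows. If $g\in C$, require that $g\notin M_1$. Otherwise, write $g$ as an alternating product of elements of $G_1\setminus C$ and $G_2\setminus C$, and require that its factors in $G_i$ lie outside $CM_i$. This is possible because $C$ is closed.

Choose $n$ with $C^{2n}\le M_1\cap M_2$, and put $N_i=M_i\cap K_i(n)$. Then $N_i\cap C=C^{2n}$ for both $i$. The element $g$ has non-trivial image in
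$$(G_1/N_1)*_{C/C^{2n}}(G_2/N_2).$$
This group is virtually free, hence residually finite. So $g$ survives in a finite quotient. ∎

**Proposition 5.3.** *If $W_{\Gamma(\Theta)}\cong W_{\Gamma(\Theta')}$ or $A_{\Gamma(\Theta)}\cong A_{\Gamma(\Theta')}$, then $\Theta\cong\Theta'$.*

*Proof.* In either case write the group as $G_1*_CG_2$. By Lemmas 3.1 and 5.2, it suffices to recover $\Theta$ from the two inclusions $C\le G_i$.

We have $G_i=\prod_{z\in V_i}H_z$, where $H_z$ is $\Sigma_6$ or $B_6$, with standard generators $\sigma_1,\dots,\sigma_5$. We also have $C=\prod_{z\in V_i}C_z$, where $C_z=\langle\sigma_1,\sigma_3,\sigma_5\rangle$ is generated by the edges at $z$.

*Claim. If $x,y\in C_z$ are non-trivial, then $x$ fails to commute with some $H_z$-conjugate of $y$.*

In $\Sigma_6$, the normal closure of $y$ contains the alternating group, whose centraliser is trivial.

In $B_6$, Lemma 2.3 allows us to conjugate $x$ and $y$ separately so that their $\sigma_1$-exponents $\alpha$ and $\beta$ are non-zero. Forgetting strands $4,5,6$ defines a homomorphism to $B_3$ from the group of braids preserving $\{1,2,3\}$. It sends
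$$x^2\mapsto\sigma_1^{2\alpha},\qquad \sigma_2y^2\sigma_2^{-1}\mapsto\sigma_2\sigma_1^{2\beta}\sigma_2^{-1}.$$
Under the standard map $B_3\to\mathrm{SL}_2(\mathbb Z)$, these become non-trivial unipotent matrices with different fixed lines. They do not commute, so neither do $x$ and $\sigma_2y\sigma_2^{-1}$. This proves the claim.

For a subset $Y\subseteq C$, consider the centraliser in $C$ of the normal closure of $Y$ in $G_i$. By the claim, it is the product of those $C_z$, with $z\in V_i$, to which $Y$ projects trivially. The groups $C_z$, for $z\in V_i$, are therefore the minimal non-trivial subgroups arising in this way. This recovers the vertices of $\Theta$.

Finally, $C$ is a free module with basis $J$ over $\mathbb Z/2$ or $\mathbb Z$. So the number of edges joining $z_1\in V_1$ to $z_2\in V_2$ is the rank of $C_{z_1}\cap C_{z_2}$. ∎

**End of the proofs of Theorems A and C.** We count the multigraphs $\Theta$. For $\tau\in\Sigma_k$, let $\Theta_\tau$ be the cycle $p_1q_1p_2q_2\cdots p_kq_k$ together with additional edges $p_iq_{\tau(i)}$. It is connected, bipartite and $3$-regular.

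An isomorphism from $\Theta_\tau$ to a fixed multigraph $\Theta$ sends $p_1,q_1,\dots,p_k,q_k$ to the vertex sequence of a walk in $\Theta$, and this sequence determines $\tau$. There are at most $2k\cdot3^{2k-1}\le k\,9^k$ such sequences. So the $\Theta_\tau$ represent at least $(k-1)!/9^k$ isomorphism classes. Choose one multigraph $\Theta$ from each class.

The groups $A_{\Gamma(\Theta)_+}$ are all isomorphic, by Lemma 5.1 and Proposition 2.1. The groups $W_{\Gamma(\Theta)_+}$ are pairwise non-isomorphic, by Lemma 3.2 and Proposition 5.3. This proves Theorem A.

The virtually free groups $W_{\Gamma(\Theta)}$ have the same profinite completion, by Lemma 5.1 and Proposition 2.2. They are pairwise non-isomorphic by Proposition 5.3. The same two statements hold for the groups $A_{\Gamma(\Theta)}$, which are residually finite by Lemma 5.2. This proves Theorem C. ∎

## 6. What remains open

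A move that only replaces generators by conjugates preserves the Coxeter group. By Theorem A, no collection of such moves can classify Artin groups up to isomorphism. By Theorem B, such moves produce no defining graphs beyond those already given by elementary twists. Any complete list of moves must account for the isomorphisms of Proposition 2.1.

We do not decide the full isomorphism problem for Artin groups. Nor do we settle the strong twist conjecture of [JMS], which asks for twist equivalence of the generating sets themselves.

Propositions 2.1 and 2.2 suggest a replacement for the statement that an Artin group determines its Coxeter group.

**Question.** If $A_\Gamma\cong A_{\Gamma'}$, must $W_\Gamma$ and $W_{\Gamma'}$ have isomorphic profinite completions?
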